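\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\nib}[1]{\noindent {\bf #1}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\emptyset}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{\Delta}
\newcommand{\OO}{\Omega}
\newcommand{\Ups}{\Upsilon}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\def\qed{\hfill $\Box$\medskip}

\title{Counting designs with large blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to polylogarithmic factors, the logarithm of the number of Steiner systems
of any fixed strength $r \ge 2$ whose block size $q$ may grow as a power of the number $n$ of points.
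For every admissible $n \ge q^{C(r)}$ it is $n^r q^{2-2r} (\log n)^{O(1)}$, and the upper bound
holds for all $n>q$. Once $q^{r-1}$ exceeds a large multiple of $\log n$, the formula that is known
for fixed block size would predict that there are no such systems at all.
\end{abstract}
\maketitle

\section{Introduction}

How many Steiner systems are there if the blocks grow with the number of points?
(A \emph{Steiner system} with parameters $(n,q,r)$ is a family of $q$-subsets of an $n$-set,
called \emph{blocks}, that covers every $r$-subset exactly once.)
Write $D(n,q,r)$ for the number of these on $[n]=\{1,\dots,n\}$, and let $k=\binom{q}{r}$.
This number is zero unless $n$ is \emph{admissible}, meaning that $\binom{q-i}{r-i}$ divides
$\binom{n-i}{r-i}$ for $0 \le i<r$. For fixed $q$ and $r$ it is positive for all large admissible $n$,
by theorems of Wilson \cite{W1} for $r=2$ and Keevash \cite{K1} in general (see also \cite{GKLO,DP}).
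Keevash \cite{K2}, extending an upper bound of Linial and Luria \cite{LL}, went on to prove
\begin{equation} \label{fixed}
D(n,q,r) = \Big( (1+o(1))\, e^{1-k} \tbinom{n-r}{q-r} \Big)^{\binom{n}{r}/k}.
\end{equation}
This is what one would guess by treating the blocks as random. If we fix $r$ and let $q$ grow,
then the right side falls below $1$ as soon as $q^{r-1}$ exceeds a large multiple of $\log n$.
We find the law that takes over.

\begin{theo} \label{main}
For every $r \ge 2$ there is $C$ such that if $q>r$ and $n \ge q^C$ is admissible then
\[ C^{-1} \frac{n^r}{q^{2r-2}} \log q \ \le \ \log D(n,q,r) \ \le \ C \frac{n^r}{q^{2r-2}} (\log n)^{2r}. \]
The upper bound holds for all $n>q>r$.
\end{theo}

The main term in the logarithm of \eqref{fixed} has order $n^r q^{1-r} \log n$, so the power of $q$ doubles.
The new exponent has a simple source. A complete $q$-partite $r$-graph with parts of prime size about $q$
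has order $q^{2r}$ edges, and it has a decomposition into blocks that can be relabelled in
$\exp(\Theta(q^2 \log q))$ ways. The lower bound will follow by constructing systems that consist almost
entirely of such pieces. The upper bound says that no other mechanism does substantially better.

The lower bound includes the statement that $D(n,q,r)>0$. The best general bound that we know of
for the onset of existence is that of Keevash \cite{K3}, which requires $\log n$ to be of order
$q^{3r+1}\log q$. For blocks of polynomial size, Kuzjurin \cite{Ku} constructed approximate systems, and
Kuperberg, Lovett and Peled \cite{KLP} counted designs in which each $r$-set is covered many times.
The closest precedents for Theorem \ref{main} concern mutually orthogonal Latin squares,
a partite analogue of the case $r=2$. Donovan and Grannell \cite{DG} gave lower bounds from product
constructions, and Boyadzhiyska, Das and Szab\'o \cite{BDS} showed by the entropy method that there are
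at most $\exp(m^2 (\log m)^{O(1)})$ tuples of such squares of order $m$, however long the tuples are.

The next four sections prove the lower bound, by way of a decomposition theorem for nearly complete
simplicial complexes. We follow the template and absorption plan of \cite{K1,K2}, but a nibble is not
available, so the template has to cover almost everything. Section \ref{sec:upper} proves the upper bound,
and can be read independently. We end with some open problems.

\section{Decompositions of full complexes}

Until Section \ref{sec:upper} we fix $r$ and consider sequences of instances with $n \to \infty$
and $r<q=n^{o(1)}$. Conclusions are asserted for large $n$. Error terms are then automatically uniform
over instances with the same exponents in their hypotheses, as we can pass to the worst instance for each $n$.
An event holds \emph{whp} if it fails with probability $\exp(-n^{\OO(1)})$.
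We write $(x)_j=x(x-1)\cdots(x-j+1)$ and $N=(q)_r$.

A \emph{complex} on a set $V$ of $n$ points is a nonempty family $G$ of subsets of $V$ (\emph{faces})
that is closed under taking subsets. We do not require single points to be faces.
We write $G_i$ for the set of faces of size $i$ (\emph{$i$-faces}), and call the members of $G_r$ \emph{edges}.
The \emph{link} of a face $f$ is the complex $G(f)=\{F \sub V \sm f: F \cup f \in G\}$ on $V$,
and $G[U]$ is the complex on $U$ formed by the faces inside $U$.
A point $v \notin F$ \emph{extends} $F$ if $F+v$ is a face. We say that $G$ is \emph{$\delta$-full} if
every face of size at most $1/\delta$ is extended by all but at most $\delta n$ points,
and \emph{full} if this holds with $\delta=n^{-\OO(1)}$.

We identify sets and multisets with integer vectors. For a $q$-set $Q$ let $\pl Q$ be the sum of its
$r$-subsets, and extend $\pl$ linearly. An integer vector $J$ indexed by $r$-sets is \emph{divisible} if
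$\binom{q-i}{r-i}$ divides $\sum_{e \supseteq f} J_e$ for every $i$-set $f$ and $0 \le i \le r$.
Every $\pl\Phi$ is divisible. If $J$ is divisible then so is its link $J(f)$, given by $J(f)_g=J_{f \cup g}$,
for the parameters $(q-|f|,r-|f|)$. A \emph{decomposition} of $J$ is $\Phi \ge 0$ with $\pl\Phi=J$.

\begin{theo} \label{decomp}
Let $r \ge 0$, and let $G$ be a full complex such that $G_r$ is divisible.
Then $G_r$ has a decomposition into $q$-faces. If $r \ge 1$ then it has at least
$\exp(c\, n^r q^{2-2r}\log q)$ of them, where $c>0$ depends only on $r$.
\end{theo}

\nib{Proof of the lower bound in Theorem \ref{main}.}
If no $C$ worked, there would be counterexamples with $n \ge q^C$ and $C \to \infty$, so with $q=n^{o(1)}$.
This contradicts Theorem \ref{decomp} for the complex of all subsets of $[n]$. \qed

\subsection{Strategy}

The \emph{blow-up} $H(M)$ of an $r$-graph $H$ replaces each vertex by a \emph{group} of $M$ points
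and each edge by the $M^r$ sets taking one point from each of its groups.
If $p \ge q$ is prime and $\alpha_1,\dots,\alpha_q \in \mb{F}_p$ are distinct,
then the tuples $(g(\alpha_1),\dots,g(\alpha_q))$, for polynomials $g$ of degree less than $r$,
decompose $K^r_q(p)$. We call this the \emph{standard array}; its rows are the tuples
and its columns are the $q$ positions.

Let $B$ be the $r$-graph whose edges are the bases of $\mb{F}_p^r$, for a prime $p$ that is large compared
with $q$ and small compared with $n$. We prove Theorem \ref{decomp} by induction on $r$, in four steps.
\begin{description}
\item[Cells] For some $M=p^{O(1)}$, both $B(M)$ and $(B-e)(M)$ have decompositions, where $e$ is any edge of $B$.
\item[Cover] We split $V$ into groups of size $M$, labelled by vectors.
The induction hypothesis lets us cover all edges that are degenerate for this structure.
\item[Template] Almost all remaining edges are partitioned into copies of $B(M)$.
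\item[Completion] We absorb the rest by borrowing at most one blown-up edge from each copy.
\end{description}

\subsection{Random choices}

The \emph{load} of a set $g$ in a vector $\Phi$ indexed by sets is $\sum_{Q \supseteq g}|\Phi_Q|$.
We write $\DD_i(\Phi)$ for the largest load of an $i$-set, and call $\Phi$ \emph{thin} if
$\DD_{r-1}(\Phi) \le n^{1-\OO(1)}$. If $\Phi$ is thin and its sets have size at least $r-1$, then
$\DD_i(\Phi) \le n^{r-i-\OO(1)}$ for all $i<r$.

We use the Chernoff bound in the following form. If $X$ is a sum of successively revealed variables in $[0,c]$,
whose conditional means always sum to at most $\mu$, then $\mb{P}(X>2\mu) \le e^{-\mu/3c}$.
We also use three simple facts about a full complex $G$.
\begin{enumerate}[(F1)]
\item If $F$ is a face of size $n^{o(1)}$ then $G(F)$ is full. Also, $n^{o(1)}$ independent uniform points
are distinct, avoid $F$ and form a face with $F$ with probability $1-n^{-\OO(1)}$.
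\item Suppose that we forbid some nonempty sets of bounded size, so that for each face $f$ with no forbidden subset
there are at most $n^{1-\OO(1)}$ points $v$ with $f+v$ forbidden. Then the faces with no forbidden subset form a full complex.
\item If $U$ contains each point independently with probability at least $n^{-1+\OO(1)}$ then whp $G[U]$ is full.
\end{enumerate}
The first two are immediate. The third follows from the Chernoff bound and a union bound over faces of size
at most $n^\gamma$, for small $\gamma>0$.

The next lemma turns an existence statement for all full complexes into a well-spread random choice.

\begin{lemma} \label{spread}
Fix $0 \le s \le h$. Let $G$ be full, and let certain subsets of $G_q$ be called solutions.
Suppose that every full subcomplex with the same faces of size at most $s$ as $G$ contains a solution with $\DD_s=n^{o(1)}$.
Then there is a random solution that always has $\DD_s=n^{o(1)}$, in which each set $g$ with $s \le |g| \le h$
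has expected load at most $n^{s-|g|+o(1)}$.
\end{lemma}

\nib{Proof.}
Fix a small $\gamma>0$. By the minimax theorem it suffices, given a probability vector $w$ on these sets $g$,
to find a solution $\mc{C}$ with $\DD_s(\mc{C}) \le n^\gamma$ and
\[ \Sigma := \sum_{Q \in \mc{C}} \sum_{g \sub Q} w(g) n^{|g|-s} \le n^{(h+1)\gamma}. \]
We then let $\gamma \to 0$ slowly. Put $W(g)=\sum_{g' \supseteq g} w(g')$.
Forbid each $g$ with $s<|g| \le h$ such that $W(g)>n^{\gamma-1}W(g-v)$ for all $v \in g$.
As $\sum_{v \notin f} W(f+v) \le hW(f)$, we can apply (F2), and find a solution $\mc{C}$ with $\DD_s(\mc{C})=n^{o(1)}$
whose members have no forbidden subsets. Deleting points one at a time, each $g$ in the sum has an $s$-subset $e$ with
$w(g) \le n^{(\gamma-1)(|g|-s)} W(e)$. Since $\sum_{|e|=s} W(e) \le 2^h$, we get
$\Sigma \le n^{h\gamma}(q+1)^h 2^h \DD_s(\mc{C})$. \qed

\section{Integral relaxations}

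Here we solve $\pl\Phi=J$ in integers, with control on the loads.
We use the theorem of Graver and Jurkat \cite{GJ} and Wilson \cite{W2} that, on a set of at least $q+r$ points,
every divisible $J$ is of the form $\pl\Phi$. We also need Wilson's `local decoders', with polynomial coefficients.

\begin{lemma} \label{decode}
If $e \sub Z$ with $|e|=r$ and $|Z|=q+r$, then $Ne=\pl\Psi$ for some $\Psi$ supported on $q$-subsets of $Z$
with $\sum_Q |\Psi_Q|=q^{O(1)}$.
\end{lemma}

\nib{Proof.}
Let $\Psi_Q=(-1)^j (r-j)!\,(q-r+j-1)_j$, where $j=|e \sm Q|$. If $|e \sm e'|=d$ then
$(\pl\Psi)_{e'}=\sum_j (-1)^j \binom{d}{j} (q-d)_{r-j} (q-r+j-1)_j$. For $d=0$ this is $N$.
For $d \ge 1$ the product of the last two factors is $\frac{(q-d)!}{(q-r-1)!}(q-r+j-1)_{d-1}$,
a polynomial in $j$ of degree $d-1$, so the sum vanishes. \qed

We say that $\mc{C} \sub G_q$ \emph{generates} $G$ if every divisible $J \in \mb{Z}^{G_r}$ equals $\pl\Phi$
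for some $\Phi \in \mb{Z}^{\mc{C}}$.

The next two proofs use a \emph{push} into a set $U$. Let $\mc{A}$ be a family of faces of size at most $r$,
disjoint from $U$ and closed under taking subsets. Let $U_f \sub U$ for $f \in \mc{A}$, with $U_\es=U$
and $U_f \sub U_{f'}$ whenever $f' \sub f$. For nonempty $f \in \mc{A}$, suppose that $\mc{C}_f$ generates $G(f)[U_f]$
with parameters $(q-|f|,r-|f|)$. Let $J$ be divisible and supported on edges $f \cup g$ with $f \in \mc{A}$ and $g \sub U_f$.
We treat the nonempty $f \in \mc{A}$ in decreasing order of size. When we reach $f$, the current link $J(f)$
is divisible and supported in $U_f$, so we can cancel it using the sets $f \cup Z$ with $Z \in \mc{C}_f$.
This preserves the condition on the support. At the end, $J$ is supported in $U$.

\begin{lemma} \label{gen}
Every full complex $G$ is generated by some $\mc{C}$ with $\DD_r(\mc{C})=n^{o(1)}$.
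\end{lemma}

\nib{Proof.}
We use induction on $r$. For $r=0$ one $q$-face suffices. Let $r \ge 1$, let $t$ be a large constant and $\gamma=1/(t+1)$.
Choose $V=W_0 \supseteq \dots \supseteq W_t$, keeping each point with probability $n^{-\gamma}$ at each step.
By (F1) and (F3) we can assume that $|W_l| \sim n^{1-l\gamma}$, that $G(f)[W_l]$ is full for all $l$ and all faces $f$
of size at most $r$, and that $W_t$ is a face.

For each $l<t$ we push from $W_l$ into $W_{l+1}$, with every $U_f=W_{l+1}$. We choose the $\mc{C}_f$ independently
by the induction hypothesis and Lemma \ref{spread}, with $s=r-|f|$ and $h=r$. Fix an $r$-set $g$.
It can only receive load from $f \supseteq g \sm W_{l+1}$. If $f$ has $i$ further points then
$|g \cap W_{l+1}|=s+i$, so the load from $f$ is at most $n^{o(1)}$ and has mean at most $|W_{l+1}|^{-i}n^{o(1)}$.
There are at most $|W_l|^i$ such $f$, so whp the total load is at most $n^{r\gamma+o(1)}$.

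Finally, fix a $(q+r)$-set $U \sub W_t$, and add all $q$-subsets of $W_t$ with at most $r$ points outside $U$.
There are at most $n^{r\gamma+o(1)}$ of these. By the Graver--Jurkat--Wilson theorem they allow us to push into $U$
and then cancel what is left. As $\gamma$ can be arbitrarily small, the lemma follows. \qed

\begin{lemma} \label{int}
Let $r \ge 1$, let $G$ be full, and let $L \sub G_r$ be thin and divisible.
Then $L=\pl\Phi$ for some thin $\Phi \in \mb{Z}^{G_q}$.
\end{lemma}

\nib{Proof.}
We first find a solution whose support $\mc{C}$ is thin. Add a copy $V'$ of $V$, and declare a subset of $V \cup V'$
to be a face if it projects injectively to a face of $G$. It suffices to work in this full complex, with $L$ inside $V$,
and then project.

Let $\sigma_j=n^{-\gamma(r2^{r+1})^j}$ for $0 \le j \le r$, where $\gamma>0$ is a small constant.
For each $f \sub V$ with $|f| \le r$, choose independently a random $X_f \sub V'$ of density $\sigma_{|f|}$,
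and let $U_f=\bigcap_{f' \sub f} X_{f'}$. For $|f|=j$ the density $\rho_j$ of $U_f$ satisfies
$\sigma_j^{1+1/2r} \le \rho_j \le \sigma_j$. We push into $U_\es$, where $\mc{A}$ consists of $L$ and all faces
in $V$ of size less than $r$, and then finish with a generating set $\mc{C}_\es$ for $G[U_\es]$.
Given the sets $U_f$, we choose the $\mc{C}_f$ independently by Lemmas \ref{gen} and \ref{spread}.
(Whp every $G(f)[U_f]$ is full and $|U_f| \sim \rho_{|f|}n$. If this fails for $f$, we take $\mc{C}_f=\es$.)

Fix an $(r-1)$-set $g$, and put $g_0=g \cap V$ and $g_1=g \cap V'$. We bound the load on $g$ from the faces
$f \supseteq g_0$ of size $j=|g_0|+i$. Note that $|g_1|=r-j+i-1$.
If $i=0$ then $f=g_0$, and the load is at most $|U_f|n^{o(1)} \le n^{1-\gamma+o(1)}$.

Suppose $i \ge 1$, and condition on the $X_{f'}$ with $|f'|<j$. The contributions of different $f$ are independent,
and each is at most $n^{o(1)}$. If $j<r$ then $|g_1| \ge i$, and a contribution requires $g_1 \sub X_f$.
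So the total has mean at most
\[ n^i \cdot \sigma_j^i \cdot (\rho_j n)^{1-i} n^{o(1)} \le \sigma_j^{1/2} n^{1+o(1)}. \]
If $j=r$ then the mean is at most $\DD_{r-i}(L)(\rho_r n)^{1-i}n^{o(1)}$, which is $n^{1-\OO(1)}$ for small $\gamma$.
By the Chernoff bound, whp $\mc{C}$ is thin.

Now reduce the coefficients of our solution modulo $N$ into $[0,N)$. This gives a thin $\Phi_1$ with
$L-\pl\Phi_1=NL'$, where $L' \in \mb{Z}^{G_r}$ is thin. For each edge $e$, taken $|L'_e|$ times,
choose independently a uniform $(q+r)$-face $Z \supseteq e$, and add to $\Phi_1$ the decoder of Lemma \ref{decode}
with the sign of $L'_e$. By (F1), an $(r-1)$-set $g$ lies in $Z$ with probability at most $n^{-|g \sm e|+o(1)}$.
So the expected number of $Z$ containing $g$ is at most
$\sum_{i<r} \DD_i(L') n^{i-r+1+o(1)} \le n^{1-\OO(1)}$, and whp the result is thin. \qed

For nearly constant vectors we can avoid negative coefficients.

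\begin{lemma} \label{pos}
Let $G$ be full and let $J \in \mb{Z}^{G_r}$ be divisible, with all entries $(1 \pm n^{-\OO(1)})\mu$
for some $\mu \ge n^2$. Then $J$ has a decomposition into $q$-faces.
\end{lemma}

\nib{Proof.}
Sample $n^{r+1}$ independent uniform $(q+r)$-faces $Z$. By (F1), whp each edge lies in $(1 \pm n^{-\OO(1)})d$
of them, for some $d=n^{1+o(1)}$. Give weight $\lfloor \mu/dk \rfloor$ to each $q$-subset of each $Z$, and call the sum $\Theta_0$.
The entries of $J-\pl\Theta_0$ have absolute value at most $n^{-\OO(1)}\mu$.
By Lemma \ref{gen} there is $\Theta_1 \ge 0$ with $\DD_r(\Theta_1)=n^{o(1)}$ such that
$J-\pl\Theta_0-\pl\Theta_1=NJ'$ with $J'$ integral.
Share each $J'_e$ as evenly as possible among the sets $Z \supseteq e$, and apply Lemma \ref{decode}.
This changes each weight by at most $q^{O(1)}(n^{-\OO(1)}\mu/d+1)$, which is less than $\lfloor \mu/dk \rfloor$. \qed

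\section{Cells}

From now on $r \ge 1$. In this section we show that divisible full complexes have decomposable blow-ups of polynomial size.

\subsection{Gluing}

Wilson's `block spreading' construction \cite{W3}, extended to higher strength by Blanchard \cite{Bl},
lifts a multiple cover to an exact cover of a blow-up. Its blow-up factor is exponential in $q$.
We show that a polynomial factor suffices if the lifting data have bounded complexity.
The idea of Step 2 below comes from cryptography, namely Blom's key distribution scheme \cite{Blom}
and the conditional disclosure of secrets \cite{GIKM}.

Let $\ell$ be prime, $F=\mb{F}_\ell$, and let $X$ be a set with $|X| \le \ell$.
A \emph{pattern} on a $q$-set $Q \sub X$ assigns a function $y_e \in F^e$ to each $r$-subset $e$ of $Q$.
Given a partition of $Q$ into classes, the \emph{type} of $e$ is the multiset of classes of its points.
A pattern has \emph{complexity} at most $c$ if there are a partition into at most $c$ classes,
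and functions $f_\beta:Q \to F$, such that $y_e=f_\beta|_e$ whenever $e$ has type $\beta$.

\begin{lemma} \label{glue}
Given $r$ and $c$ there is $C$ with the following property. If $\ell>2k$ and $Z=F^C$, then there are maps
$\chi_e:Z^e \to F^e$ for $e \in \binom{X}{r}$ such that, for every pattern $(y_e)$ of complexity at most $c$ on any $Q$,
some subset of $Z^Q$ restricts bijectively onto $\chi_e^{-1}(y_e)$ for every $e \in \binom{Q}{r}$.
\end{lemma}

\nib{Proof.}
Fix distinct $\alpha_v \in F$ for $v \in X$. For $e=\{v_1,\dots,v_r\}$, a function $y \in F^e$ corresponds
bijectively to the $r$ numbers
\begin{equation} \label{moments}
\mu_j(y) = \prod_{i<i'} (\alpha_{v_{i'}}-\alpha_{v_i}) \cdot \sum_i \alpha_{v_i}^j\, y(v_i), \qquad 0 \le j<r.
\end{equation}
For an $r$-linear form $T$, write $\Alt T(w_1,\dots,w_r)=\sum_\sigma \sgn(\sigma)T(w_{\sigma(1)},\dots,w_{\sigma(r)})$.

Consider a pattern on $Q$. Let $h(v) \in F^R$ list the values $1_{v \in I}\alpha_v^i$ and
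$1_{v \in I}\alpha_v^i f_\beta(v)$, over all classes $I$, types $\beta$ and $0 \le i \le 2r$.
After padding, $R$ depends only on $r$ and $c$. Expanding \eqref{moments} shows that $\mu_j(y_e)$ is an $r$-linear form
in $h(v_1),\dots,h(v_r)$. It is antisymmetric in $v_1,\dots,v_r$, and $\ell>r$, so
$\mu_j(y_e)=\Alt P_j(h(v_1),\dots,h(v_r))$ for some forms $P_j$ that do not depend on $e$.
We give each $v \in Q$ a symbol $z_v=(x_v,t_v,\lambda_v)$, depending on parameters introduced in three steps.

\emph{Step 1.} The first parameter is an $R$-tuple $g$ of polynomials of degree less than $r$.
Let $x_v=h(v)+g(\alpha_v)$. For each $e$, the map $g \mapsto (x_v)_{v \in e}$ is a bijection onto $(F^R)^e$.
Put
\[ a_v=(1,\alpha_v,\dots,\alpha_v^{r-1},x_v) \in W:=F^{r+R}. \]
Any $r$ of these vectors are independent. For fixed $g$, the vector $h(v)$ is a linear function of $a_v$.
So $\mu_j(y_e)=\OO_j(a_{v_1},\dots,a_{v_r})$, for some alternating forms $\OO_j$ on $W$ that depend on $g$.

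\emph{Step 2.} Given $g$, the second parameter ranges over the affine space $\mc{T}$ of tuples $(T_0,\dots,T_{r-1})$
of $r$-linear forms on $W$ with $\Alt T_j=\OO_j$. Let $t_v$ be the tuple of $(r-1)$-linear forms
$t_{v,j}=T_j(a_v,\cdot,\dots,\cdot)$. Then
\begin{equation} \label{read}
\sum_\sigma \sgn(\sigma)\, t_{v_{\sigma(1)},j}(a_{v_{\sigma(2)}},\dots,a_{v_{\sigma(r)}}) = \mu_j(y_e), \qquad 0 \le j<r.
\end{equation}
We claim that these are the only constraints on $(t_v)_{v \in e}$. Extend $a_{v_1},\dots,a_{v_r}$ to a basis of $W$,
and write $T_j$ as an array. The forms $t_{v,j}$ with $v \in e$ list the entries with first index in $[r]$.
The condition $\Alt T_j=\OO_j$ imposes one equation for each $r$-set of indices, and these equations involve
disjoint sets of entries. The equation for $[r]$ is \eqref{read}. Every other equation involves an entry
with first index outside $[r]$, so can be satisfied whatever the listed entries are. This proves the claim.
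It follows that the fibres of the map from $\mc{T}$ to $(t_v)_{v \in e}$ are affine spaces,
of a dimension $d$ that depends only on $r$ and $R$.

\emph{Step 3.} The third parameter ranges over $F^{(r-1)d}$. Given $g$, we choose affine maps
$\lambda_v:\mc{T} \times F^{(r-1)d} \to F^d$ such that, for every $e$, the map $(\lambda_v)_{v \in e}$
is bijective on the product of each fibre with $F^{(r-1)d}$. A uniformly random choice fails for a given $e$
only if a uniformly random square matrix is singular, which has probability at most $2/\ell$.
As $\ell>2k$, a suitable choice exists.

For $z \in Z^e$, let $\chi_e(z)$ be the $y \in F^e$ for which $\mu_j(y)$ equals the left side of \eqref{read} for all $j$.
This definition does not involve $Q$ or the pattern. By the three steps, each $z \in \chi_e^{-1}(y_e)$ arises
from exactly one choice of the parameters, and no other $z \in Z^e$ arises. \qed

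\subsection{Packing boxes}

Lemma \ref{glue} lets us cut a block into boundedly many pieces and place them independently.
Let $b=b(r)$ be a large constant. Partition $[q]$ into $r$ singleton classes and at most $b$ further classes
of size at most $\lceil q/b \rceil$. A \emph{box} is the $r$-graph formed by all $r$-subsets of $[q]$ of one type.
The \emph{special} box is the single edge formed by the $r$ singleton classes.

\begin{lemma} \label{box}
If $q=y^{o(1)}$ and $w(k-1) \le (1-\frac{1}{4k})\binom{y}{r}$, then $K^r_y$ contains $w$ copies of each
box other than the special one, with all copies edge-disjoint.
\end{lemma}

\nib{Proof.}
Choose a prime $m \in [\sqrt{y},2\sqrt{y}]$. Let $y_1=\lfloor y/m \rfloor$ and $w_1=\lceil w/m^r \rceil$,
so that $w_1=O((y_1/q)^r)$, with a constant that does not depend on $b$. We work in $K^r_{y_1}(m)$.

First consider the boxes whose type has a repeated class. These only occur if $q>b$.
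There are at most $(b+r)^{r-1}$ of them, each with at most $q'=\lfloor 2rq/b \rfloor$ vertices.
A standard array, for a prime between $y_1/4q'$ and $y_1/q'$, gives at least $(by_1/8rq)^r$ edge-disjoint
$q'$-cliques in $K^r_{y_1}$. For large $b$ this exceeds $w_1(b+r)^{r-1}$, so we can place $w_1$ copies of each
of these boxes in $K^r_{y_1}$. Using standard arrays again, each copy blows up to $m^r$ edge-disjoint copies.

Every other box $\beta$ is a complete $r$-partite $r$-graph. So the blow-up of any one edge of $K^r_{y_1}$
contains at least $(1-rq/m)m^r/|\beta|$ edge-disjoint copies of $\beta$, and it suffices to allot to $\beta$
any $w_1|\beta|(1+O(q/m))+1$ unused edges. In total we need $w_1(k-1)(1+O(q/m))+O(1)$ edges of $K^r_{y_1}$,
which is less than $\binom{y_1}{r}$ because $k=y^{o(1)}$. \qed

\subsection{Decomposing blow-ups}

The special edges will now fill all remaining gaps exactly.

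\begin{lemma} \label{blowup}
There is $C=C(r)$ with the following property. Let $H$ be a full complex on $u$ points, with $q=u^{o(1)}$ and $H_r$ divisible.
Let $\ell \in [u^3,2u^3]$ be prime. Then $H_r(\ell^C)$ has a decomposition in which every block projects bijectively to a face of $H$.
\end{lemma}

\nib{Proof.}
We will find a decomposition of $\ell^r H_r$ into $q$-faces, and a pattern of complexity at most $b+r$ on each of its blocks,
so that for every edge $e$ the $\ell^r$ blocks containing $e$ give each element of $F^e$ exactly once as $y_e$.
Lemma \ref{glue} then completes the proof: an edge $z \in Z^e$ is covered once, by a lift of the block with $y_e=\chi_e(z)$.

By Hoheisel's theorem \cite{H}, there is always a prime within $x^{1-\OO(1)}$ of $x$, on either side.
So we can enlarge the point set to prime size $(1+u^{-\OO(1)})u$. Take $w$ standard arrays with $q$ columns over
the enlarged set, and permute the symbols in every column of every array independently at random.
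Keep the rows whose entries are distinct and form a face, and call this multiset of faces $\mc{B}$.

Fix an edge $e$. In each array, each of the $N$ injections $e \to [q]$ determines one row.
Its other entries are independent and uniform, so it is kept with probability at least $1-\eps$,
where $u^{-1/2} \le \eps \le u^{-\OO(1)}$. Let $\rho=\sqrt{\eps}$ and $w=\lfloor (1-\rho)\ell^r/N \rfloor$.
By the Chernoff bound, whp every edge lies in between $(1-2\eps)wN$ and $wN$ members of $\mc{B}$.
Then $\ell^r H_r-\pl\mc{B}$ is divisible, with entries $(1+O(\rho))\rho\ell^r$.
By Lemma \ref{pos} it has a decomposition $\Theta$ into $q$-faces.

It remains to choose the patterns. Set aside $Y \sub F$ of size $\lfloor \ell/4rk \rfloor$.
Since $w(k-1) \le (1-1/k)\ell^r/r!$, Lemma \ref{box} applies on $F \sm Y$.
For $i \in [w]$ and each non-special box $\beta$, let $f_{i,\beta}$ be the embedding of the $i$th copy of $\beta$.
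For a row $x$ of the $i$th array that was kept, and a set $S$ of positions in the box $\beta$, we put
$y_e(x_s)=f_{i,\beta}(s)$ for $s \in S$, where $e=\{x_s:s \in S\}$. The image of $y_e$ determines $i$ and $S$.
Then $y_e$ determines the position of each point of $e$, and so the row. Thus no value of $y_e$ is used twice.

Next, for each block $Q$ of $\Theta$ in turn, we choose a function $f:Q \to Y$ and put $y_e=f|_e$ for all $e$.
A random $f$ repeats an earlier value with probability at most $k \cdot 2\rho\ell^r/|Y|^r<1$, so we can avoid repeats.

Finally, for each edge $e$, the number of unused elements of $F^e$ equals the number of blocks of $\mc{B}$
whose special edge is $e$. We assign them by any bijection. This does not affect the bound on complexity,
as the special edge is the only one of its type. \qed

Fix a prime $p_0 \in [q,2q]$. For a prime $p$, let $B$ be the $r$-graph of bases of $\mb{F}_p^r$, on the nonzero vectors.
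All edges of $B$ are equivalent under $GL_r(\mb{F}_p)$.

\begin{lemma} \label{cell}
If $q=p^{o(1)}$ then there is $M=p^{O(1)}$ such that each of $B(M)$ and $(B-e)(M)$, for any edge $e$,
is an edge-disjoint union of copies of $K^r_q(p_0)$, each having its $q$ parts in $q$ different groups.
\end{lemma}

\nib{Proof.}
Define $H$ on the vertex set of $B(N)$. A set is a face if its points lie in different groups, and any at most $r$ of
the corresponding vectors are independent. For $B-e$ we also require that these vectors do not include all of $e$.
In both cases $H$ is full. Also $H_r$ is divisible, as sets of size less than $r$ have degree divisible by $N$.
Apply Lemma \ref{blowup} to both complexes with the same $\ell$, and then blow up by $p_0$. This gives $M=N\ell^C p_0$. \qed

\section{Completion}

We now prove Theorem \ref{decomp}. For $r=0$ any one $q$-face is a decomposition.
Let $r \ge 1$, and assume the theorem for smaller $r$. Suppose that $G$ is $n^{-a}$-full, where $0<a \le 1/4$, and let $\gamma=a/2$.
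Choose a prime $p$ with $q=p^{o(1)}$ and $p=n^{o(1)}$, and let $B$ and $M=n^{o(1)}$ be as in Lemma \ref{cell}.
Choose $d$ with $p^d=n^{\gamma+o(1)}$. By \cite{H} there is a prime $m$ with $n-n^{1-\OO(1)} \le (p^d-1)mM \le n$.

For each nonzero $x \in \mb{F}_p^d$ we choose $m$ \emph{groups} of $M$ points, uniformly at random subject to all groups being disjoint.
These $m$ groups form the \emph{part} $V_x$, and their points have \emph{label} $x$. We can assume the following.
\begin{itemize}
\item[(P)] For each face $F$ with $|F| \le n^\gamma$ and each $x$, all but at most $4Mn^{-a}m$ groups in $V_x$
are disjoint from $F$ and form a face with $F$.
\end{itemize}
Indeed, if we expose $V_x$ one point at a time, each group fails with conditional probability at most $2Mn^{-a}$.
The Chernoff bound is strong enough for a union bound over $F$.

Let $G'$ consist of the sets $F$ of labelled points such that any at most $r$ points of $F$ have independent labels,
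and the union of the groups meeting $F$ is a face of $G$. Then $G' \sub G$. By (P), $G'$ is $\delta$-full for some
$n^{-1/2} \le \delta \le n^{-\OO(1)}$.

\subsection{Cover}

\begin{lemma} \label{cover}
There is a set of edge-disjoint $q$-faces of $G$ whose uncovered edges are $J=G'_r \sm S$, where $S$ has the following property.
For each $(r-1)$-set $g$, and each $U$ that is a part or is $V$, at most $\delta^{1/2}|U|$ points $v \in U$ have $g+v \in S$.
\end{lemma}

\nib{Proof.}
Let $\mc{F}$ be the set of faces of $G$ of size at most $r$ that are minimal non-faces of $G'$.
We treat the members $f$ of $\mc{F}$ in any order, each time covering all remaining edges that contain $f$.
Any other edges covered at that step are added to the \emph{spill} $S$. We abort if $S$ ever violates the stated property.

Consider the step for $f$, and let $s=r-|f|$. If $f \in S$ there is nothing to do.
Otherwise, let $G^f$ consist of all $F \in G(f)$ such that $F \cup f$ contains no earlier member of $\mc{F}$ and no edge of $S$.
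For any set $g$, at most $\delta n$ points $v \notin g$ have $g+v \in \mc{F}$, as this requires $g \in G'$.
Since $S$ is thin, $G^f$ is full by (F1) and (F2). Its $s$-faces form the link of $f$ in the uncovered edges,
so are divisible. By the induction hypothesis and Lemma \ref{spread}, we can choose a random decomposition of them
into $(q-|f|)$-faces of $G^f$, and add $f$ to each block, so that each $r$-set $e \not\supseteq f$ is covered
with probability at most $n^{-|f \sm e|+o(1)}$.

For $g \sub e$ and $j>|g|$, at most $\delta n^{j-|g|}$ members of $\mc{F}$ of size $j$ contain $g$.
So the conditional probabilities of adding $e$ to $S$ sum to at most $\delta n^{o(1)}$.
Also, one step adds at most $q$ edges through a given $(r-1)$-set $g$. Indeed, it adds none if $f \sub g$,
and otherwise $|f \cup g| \ge r$, so at most one new block contains $g$.
As $|U| \ge n^{1/2}$, the Chernoff bound shows that whp we do not abort. \qed

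\subsection{Template}

For each $r$-dimensional subspace $W$ of $\mb{F}_p^d$, take a standard array over $\mb{F}_m$ with a column for each nonzero $x \in W$.
Identify the symbols in column $x$ with the groups in $V_x$ by a uniformly random bijection, independently for all $W$ and $x$.
Each row gives a \emph{cell}. Its points are those of the $p^r-1$ chosen groups, and its edges are the $r$-sets of these
points with independent labels. So each cell is a copy of $B(M)$, and each edge of $G'$ is an edge of exactly one cell.
A cell is \emph{good} if its point set is a face of $G$ and none of its edges is in $S$.
The \emph{template} $T \sub J$ is the union of the good cells.

\begin{lemma} \label{template}
Whp for each $g \in G'_{r-1}$, all but $n^{1-\OO(1)}$ points $v$ have $g+v \in T$.
\end{lemma}

\nib{Proof.}
Fix $g$, and a subspace $W$ containing its labels. Condition on the bijections in the columns of these labels.
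There are $m$ cells for $W$ that contain $g$, and they use each symbol of every other column once.
In each of these cells, the other groups are independent and uniform in their parts. Expose them one at a time.
The union of the groups meeting $g$ is a face of $G$, so by (P) and Lemma \ref{cover} the cell is bad with probability $n^{-\OO(1)}$.
A transposition in one of the bijections changes the number of bad cells by at most $2$.
By Azuma's inequality for random permutations (see \cite{McD}), whp at most $n^{-\OO(1)}m$ of the $m$ cells are bad.
There are at most $p^d$ choices of $W$, and each cell has $n^{o(1)}$ points.
So only $n^{1-\OO(1)}$ of the edges of $G'$ through $g$ lie in bad cells. \qed

It follows that the \emph{leave} $L=J \sm T$ is thin. It is divisible, as $T$ has a decomposition.
Let $G''$ consist of the faces of $G'$ that do not have $r+1$ points in a common cell.
This is full by (F2), and $G''_r=G'_r$. By Lemma \ref{int} we have $L=\pl\Phi$ for some thin $\Phi \in \mb{Z}^{G''_q}$.
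We view $\Phi$ as a list of signed blocks.

\subsection{Eliminating negative blocks}

We first modify $\Phi$ abstractly, using \emph{new} points outside $V$; points of $V$ are \emph{old}.
This is the splitting and elimination procedure of \cite{K1,K3} and \cite{DKP}.

Choose a prime $p_1=q^{O(1)}$ and distinct $\alpha_1,\dots,\alpha_q \in \mb{F}_{p_1}$ such that, for each $i$,
the products $\prod_{j \in I}(\alpha_i-\alpha_j)$ over $r$-sets $I \not\ni i$ are distinct.
A random choice works, as we need only $q^{O(1)}$ nonzero polynomials of degree at most $r$ not to vanish.
Our \emph{gadget} is $K^r_q(p_1)$. It has two decompositions: $\Ups_0$, given by the polynomials of degree less than $r$,
and $\Ups_1$, given by the monic polynomials of degree $r$. Let $O \in \Ups_0$ be the zero polynomial.
For each edge $e$ of $O$ there is one block $O^e \in \Ups_1$ containing $e$, and $O^e \cap O=e$.
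All other blocks meet $O$ in fewer than $r$ points. By our choice, the sets $O^e \sm e$ are pairwise disjoint.

\emph{Splitting.} For each signed block $P$ of $\Phi$, take a gadget with $O=P$ and all other points new.
Replace $P$ by $\Ups_1-(\Ups_0-P)$, with the sign of $P$. Now each gadget edge with a new point is in one positive
and one negative block. An old edge $e$ lies only in blocks of the form $P^e$, and the number of positive ones
exceeds the number of negative ones by $L_e \ge 0$. We pair each negative $P'^e$ with a different positive $P^e$.

\emph{Elimination.} For each pair, take a gadget with $O=P^e$, $O^e=P'^e$ and all other points new.
Add $\Ups_1-\Ups_0$, which cancels the pair. The added blocks do not contain $e$.
Every other edge of $P^e$ or $P'^e$ is still in one block of each sign. Each remaining edge of this gadget either has a point
introduced for this pair, or meets both $P^e \sm e$ and $P'^e \sm e$. In either case it belongs to no other gadget.

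We obtain $L=\pl\mc{M}^+-\pl\mc{M}^-$, where $\mc{M}^\pm \ge 0$, the blocks of $\mc{M}^-$ are edge-disjoint,
and each of their edges has a new point.

Fix a block $Q_0$ in a decomposition of $B(M)$ from Lemma \ref{cell}. Extend each $Q \in \mc{M}^-$, using further new points,
to a copy $B_Q$ of $B$ in which $Q$ is the projection of $Q_0$. The graphs $B_Q$ are edge-disjoint, and each of their edges has a new point.
Call the members of $\mc{M}^+$ and the vertex sets of the $B_Q$ \emph{pieces}. We record two properties of the construction.
\begin{enumerate}[(i)]
\item We can assign the pieces to the signed blocks of $\Phi$, with $n^{o(1)}$ for each block,
so that the old points of a piece lie in its block.
\item Each new point lies in $n^{o(1)}$ pieces, and the old points of these pieces all lie in one block of $\Phi$.
\end{enumerate}

\begin{lemma} \label{embed}
We can map the new points into $V$ so that each piece maps injectively onto a face of $G''$,
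and all edges of all the $B_Q$ map to edges of distinct good cells.
\end{lemma}

\nib{Proof.}
Map the new points independently and uniformly. There are three kinds of bad event: a piece does not map as required;
an edge of some $B_Q$ does not map into $T$; two of these edges $a,a'$ map to edges of the same cell.
Each event involves $n^{o(1)}$ new points. By the asymmetric Local Lemma (see \cite{MR}), it suffices to show that
the probabilities of the events involving any one new point sum to $n^{-\OO(1)}$.

A new point is involved in $n^{o(1)}$ events of the first two kinds. Each has probability $n^{-\OO(1)}$,
by (F1) and Lemma \ref{template}. For the third kind, fix $a$. There are $n^{o(1)}$ edges $a'$ that share a new point with $a$.
For each of them, by (ii) and (F1), with probability $1-n^{-\OO(1)}$ the set $a \cup a'$ maps injectively to a face of $G''$.
This face has at least $r+1$ points, so does not lie in a cell.
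The images of all other $a'$ are independent of that of $a$, whose cell has $n^{o(1)}$ edges.
By (i), the expected number of $a'$ that map to any given edge is at most
$\sum_{i<r}\DD_i(\Phi)n^{i-r+o(1)} \le n^{-\OO(1)}$. \qed

\nib{Proof of Theorem \ref{decomp}.}
Identify the new points with their images. The points of each $B_Q$ lie in distinct groups, as they form a face of $G''$.
Replacing each point by its group gives a copy $\hat{B}_Q$ of $B(M)$, whose point set is a face of $G$.
By permuting points within groups, we can find a decomposition of $\hat{B}_Q$ that contains $Q$. Now
\[ J = T+L = \Big( T-\sum_{Q \in \mc{M}^-} \hat{B}_Q \Big) + \sum_{Q \in \mc{M}^-} (\hat{B}_Q-\pl Q) + \pl\mc{M}^+. \]
The graphs $\hat{B}_Q$ take at most one blown-up edge from each good cell. So the first term is an edge-disjoint union
of copies of $B(M)$ and $(B-e)(M)$, each inside a face of $G$. By Lemma \ref{cell}, all three terms have decompositions
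into $q$-faces of $G$. Together with Lemma \ref{cover}, this decomposes $G_r$.

For the count, note that the first term has $(1-o(1))\binom{n}{r}$ edges. It is therefore the union of
$\OO(n^r/q^{2r})$ edge-disjoint copies of $K^r_q(p_0)$, and we may decompose each of them in any way.
Permuting the symbols in the last $q-r$ columns of a standard array gives $(p_0!)^{q-r}=\exp(\OO(q^2\log q))$
different decompositions of each copy. The implied constants depend only on $r$. \qed

\section{The upper bound} \label{sec:upper}

We now drop the assumption $q=n^{o(1)}$. Let $n>q>r \ge 2$. All implied constants depend only on $r$.
A Steiner system $\mc{S}$ has $O(n^r/q^r)$ blocks, and naming one block costs at most $q\log n$ (we measure information with natural logarithms).

We describe $\mc{S}$ in two rounds. First we name a random fraction of order $q^{1-r}\log n$ of its blocks.
We will see that this confines all the blocks to a list of $\exp(O(q^{1/r}\log^2 n))$ candidates.
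Then we count the systems inside such a list. We begin with the second round.

\subsection{Systems inside a short list}

\begin{lemma} \label{list}
Let $n>q>r \ge 1$ and $\kappa \ge \log n$. Any family $\mc{K}$ of at most $e^\kappa$ $q$-subsets of $[n]$ contains at most
$\exp(O(\kappa^r n^r q^{1-2r}))$ Steiner systems with parameters $(n,q,r)$.
\end{lemma}

\nib{Proof.}
We use induction on $r$. For $r=1$ there are $n/q$ blocks, so the bound is clear.
Let $r \ge 2$ and $q'=q-r+2$, and let $\mc{S} \sub \mc{K}$ be a system.

Suppose that $K$ is a $q$-set that is not a block, and fix an $(r-2)$-set $f \sub K$.
The blocks through $f$ induce a linear space on $K \sm f$ that is not a single line.
By the de Bruijn--Erd\H{o}s theorem \cite{dBE} it has at least $q'$ lines.
Outside $f$, the corresponding blocks have $q'$ points each and pairwise share at most one point.
So the union of the blocks that meet $K$ in at least $r$ points has size at least $q'^2/2$. In particular $n=\OO(q^2)$.

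A random choice now gives a set $X$ of $O(\kappa n/q^2)$ points that meets this union for every $K \in \mc{K} \sm \mc{S}$.
The blocks that meet $X$ determine $\mc{S}$: it consists of those $K \in \mc{K}$ that share fewer than $r$ points with each
of these blocks other than $K$. The blocks through one point form a system with parameters $(n-1,q-1,r-1)$
inside a given list of size at most $e^\kappa$. By induction, the logarithm of the number of choices for $\mc{S}$ is
\[ O(\kappa n/q^2) \cdot O(\log n+\kappa^{r-1}n^{r-1}q^{3-2r}) = O(\kappa^r n^r q^{1-2r}). \tag*{$\Box$} \]

\subsection{Counting candidates}

Let $\mc{R}$ be a family of $q$-sets, and let $K$ and $A$ be disjoint sets. We write $a_{\mc{R}}(K)$ for the number of members of $\mc{R}$
with at least $r$ points in $K$. We write $b_{\mc{R}}(K,A)$ for the number that have at least $r-1$ points in $K$ and meet $A$.
For a block $K$ of a Steiner system $\mc{S}$, the first count is $1$ and the second is large.

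\begin{lemma} \label{expand}
There is $\beta=\beta(r)>0$ such that the following holds for large $q$. Let $Y \in \mc{S}$, let $K \sub Y$ with $|K| \ge q/2$,
and let $A$ be disjoint from $Y$ with $|A| \le q$. Then $b_{\mc{S}}(K,A) \ge \beta q^{r-1}|A|$.
\end{lemma}

\nib{Proof.}
Each block counted has exactly $r-1$ points in $K$. Let $x_1,x_2,\dots$ be the sizes of their intersections with $A$.
Then $\sum x_i=\binom{|K|}{r-1}|A|$ and $\sum x_i(x_i-1) \le \binom{|K|}{r-2}|A|^2 \le q^{r-1}|A|$.
The bound follows by Cauchy--Schwarz. \qed

The key point is that few sets can imitate these two properties. The proof uses the method of conditioning on a few random samples
to remove correlations (see \cite{RT}).

\begin{lemma} \label{few}
For every $\theta>0$ there is $\eps>0$ such that the following holds for large $q$. Let $\mc{S}$ be a Steiner system.
Let $\mc{K}$ be a family of $q$-sets such that $a_{\mc{S}}(K) \le \eps q^r$ for all $K \in \mc{K}$,
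and $b_{\mc{S}}(K,K' \sm K) \ge \theta q^r$ for all distinct $K,K' \in \mc{K}$.
Then $\log|\mc{K}|=O_\theta(q^{1/r}\log^2 n)$.
\end{lemma}

\nib{Proof.}
Choose constants in the following order: $T$ large, then $L$ large, then $\eps$ and $\eta$ small.
Let $m=\lceil (q/L)^{1/r} \rceil$, so that $1 \le m^r L/q \le 2^r$.
Let $K$ be uniform in $\mc{K}$. Draw a point $v$, and a sequence of \emph{batches} of $rm$ points,
all independently and uniformly from $K$.

The entropy of $v$ given the first $j$ batches lies in $[0,\log n]$ and does not increase with $j$.
So there is $j \le \eta^{-1}\log n$ such that, writing $\sigma$ for the first $j$ batches and $\xi$ for the next,
the conditional mutual information satisfies $I(v;\xi \mid \sigma) \le \eta$.
Let $K'$ be a copy of $K$ that is conditionally independent of $(K,\xi,v)$ given $\sigma$. Then
\[ \mb{P}(K=K') \le \sum_\sigma \max_{K_0} \mb{P}(K=K_0,\sigma) \le n^{jrm}/|\mc{K}|. \]
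If this last bound exceeds $\eta$ then we are done. Otherwise we can fix a value of $\sigma$ given which
$I(v;\xi) \le 2\eta$ and $\mb{P}(K=K') \le 2\eta$. We condition on it from now on, and obtain a contradiction.

Let $\pi(x)=\mb{P}(x \in K)$, so that $\pi$ has total mass $q$. Let $v'$ be uniform in $K'$.
Then $v'$ has law $\pi/q$ and is independent of $\xi$. By Pinsker's inequality,
\begin{equation} \label{tv}
(\xi,v) \text{ and } (\xi,v') \text{ are within total variation distance } \sqrt{\eta}.
\end{equation}

Call a block $Y$ \emph{light} if $\pi(Y) \le T$. Fix an $(r-2)$-set $f$. If $Y \supseteq f$ is not light, then the sum of $\pi(x)\pi(y)$
over ordered pairs of distinct points of $Y \sm f$ is at least $T^2/4$. These pairs are different for different $Y$,
so there are at most $4q^2/T^2$ such blocks. Hence at most $4q^r/T^2 \le \theta q^r/2$ blocks that are not light have at least $r-1$ points in $K$.

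So if $K \ne K'$, at least $\theta q^r/2$ light blocks have at least $r-1$ points in $K$ and meet $K' \sm K$.
Therefore, with probability at least $(1-2\eta)\theta/2$, the first $r-1$ points of $\xi$ and the point $v'$ are distinct and lie in a light block.
By \eqref{tv}, the same holds for $v$ with probability at least $\theta/3$.

Write $\ell_Y=|Y \cap K|$, and call $Y$ \emph{rich} if it is light and $\ell_Y \ge L$.
As $a_{\mc{S}}(K) \le \eps q^r$, the blocks with $\ell_Y<L$ contribute at most $\eps L^r \le \theta/12$ to this probability. Thus
\begin{equation} \label{rich}
\mb{E} \sum_{Y \text{ rich}} (\ell_Y)_r \ge \theta q^r/4.
\end{equation}

We now use rich blocks to distinguish $v$ from $v'$. Split $\xi$ into $r$ sub-batches of size $m$,
and consider the $m^r$ tuples $g$ that take one entry from each. If $g$ has distinct entries, let $Y_g$ be the block containing them.
Let $E(x)$ be the event that $x$ lies in some light $Y_g$. Then
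\[ \mb{P}(E(v')) \le m^r T/q \le 2^r T/L. \]
To bound $\mb{P}(E(v))$ from below, let $X=\sum_g X_g$. Here $X_g=L/\ell_{Y_g}$ if $g$ has distinct entries,
$Y_g$ is rich and $v \in Y_g \sm g$; otherwise $X_g=0$. Then $X_g \le 1$, and by \eqref{rich},
\[ \mb{E}X = m^r\, \mb{E} \sum_{Y \text{ rich}} \frac{(\ell_Y)_r}{q^r} \cdot \frac{\ell_Y-r}{q} \cdot \frac{L}{\ell_Y} \ge \theta/8. \]
Next condition on $K$, $v$ and the entries of $g$, with $X_g>0$. Let $g'$ be a tuple that shares exactly $i<r$ positions of $\xi$ with $g$,
and let $g_0$ be the set of entries in these positions. The conditional mean of $X_{g'}$ is at most
\[ \sum_{Y \supseteq g_0+v} \frac{(\ell_Y-i-1)_{r-i}}{q^{r-i}} \cdot \frac{L}{\ell_Y}
\le \frac{L}{q^{r-i}} \sum_{Y \supseteq g_0+v} (\ell_Y-i-1)_{r-i-1} \le \frac{L}{q}, \]
because $g_0+v$ and any $r-i-1$ further points lie in just one block.
Hence $\mb{E}X^2 \le (1+m^r L/q)\mb{E}X \le (1+2^r)\mb{E}X$, and so
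\[ \mb{P}(E(v)) \ge \mb{P}(X>0) \ge \frac{\theta}{8(1+2^r)}. \]
For large $L$ and small $\eta$ this contradicts \eqref{tv}. \qed

\subsection{The number of Steiner systems}

\nib{Proof of the upper bound in Theorem \ref{main}.}
Take $\beta$ from Lemma \ref{expand}, let $\theta=\beta/16$, and take $\eps \le \theta$ from Lemma \ref{few}.
Let $\tau=C_1 q^{1-r}\log n$, for a large constant $C_1$. If $q$ is bounded or $\tau>1$, then the trivial bound
$\log D(n,q,r)=O(n^r q^{1-r}\log n)$ suffices. So assume that $q$ is large and $\tau \le 1$.

Given a system $\mc{S}$, let $\mc{R}$ contain each block independently with probability $\tau$.
We claim that the following all hold with positive probability.
\begin{enumerate}[(R1)]
\item $|\mc{R}| \le 2\tau|\mc{S}|$.
\item For all disjoint $K,A$ of size at most $q$, the counts $a_{\mc{R}}(K)$ and $b_{\mc{R}}(K,A)$
are within $\eps\tau q^r/2$ of $\tau a_{\mc{S}}(K)$ and $\tau b_{\mc{S}}(K,A)$, respectively.
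\item If a $q$-set $K \notin \mc{S}$ has at least $q/2$ points in a block, then $a_{\mc{R}}(K) \ge 1$.
\end{enumerate}
By Markov's inequality (R1) has probability at least $1/2$. In (R2), the counts for $\mc{S}$ are at most $q^r$.
So by the Chernoff bound each estimate fails with probability at most $2n^{-\eps^2 C_1 q/12}$,
which allows a union bound over $K$ and $A$. For (R3), fix a block $Y$ and $1 \le i \le q/2$.
There are at most $n^{2i}$ sets $K$ with $|K \sm Y|=i$. Each has $a_{\mc{S}}(K) \ge \beta q^{r-1}i$,
by Lemma \ref{expand} applied to $K \cap Y$ and $K \sm Y$. So each fails with probability at most $n^{-\beta C_1 i}$,
and the claim follows. Fix such an $\mc{R}$ for every $\mc{S}$.

Call a $q$-set $K$ \emph{plausible} if it shares fewer than $r$ points with every member of $\mc{R}$ other than itself, and
$b_{\mc{R}}(K,A) \ge \beta\tau q^r/8$ for every $A$ disjoint from $K$ with $q/4 \le |A| \le q$.
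Let $\mc{K}$ be a maximal family of plausible sets in which distinct members $K,K'$ have $|K' \sm K| \ge q/4$.
We choose $\mc{K}$ as a function of $\mc{R}$ alone.

Every block of $\mc{S}$ is plausible, by Lemma \ref{expand} and (R2). By (R3), no other plausible set has at least $q/2$ points in this block.
So $\mc{S} \sub \mc{K}$, by maximality. Also, by (R2), distinct $K,K' \in \mc{K}$ satisfy
\[ a_{\mc{S}}(K) \le 1/\tau+\eps q^r/2 \le \eps q^r \quad \text{ and } \quad b_{\mc{S}}(K,K' \sm K) \ge \theta q^r. \]
Lemma \ref{few} now gives $\log|\mc{K}| \le \kappa$, where $\kappa=\Theta(q^{1/r}\log^2 n)$.

To specify $\mc{S}$ we specify $\mc{R}$, and then a system inside $\mc{K}$. By (R1) and Lemma \ref{list},
\[ \log D(n,q,r) = O(\tau n^r q^{1-r}\log n)+O(\kappa^r n^r q^{1-2r}) = O\big(n^r q^{2-2r}(\log n)^{2r}\big). \tag*{$\Box$} \]

\section{Concluding remarks}

By (F2), Theorem \ref{decomp} also counts completions. Fix $a>0$ and let $q=n^{o(1)}$ with $n$ admissible.
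Then any edge-disjoint family of $q$-sets, with each $(r-1)$-set in at most $n^{1-a}$ of them,
extends to a Steiner system in $\exp(\OO(n^r q^{2-2r}\log q))$ ways.

Our two bounds on $\log D(n,q,r)$ differ by a polylogarithmic factor, and we have not determined the correct one.
It is natural to ask whether the lower bound gives the true order when $q$ is a power of $n$.
We also do not know how far \eqref{fixed} remains valid as $q$ grows. Theorem \ref{main} shows that it fails
when $q^{r-1}$ is a large multiple of $\log n$, but says nothing about the nature of the transition.

Finally, our proof gives no useful value for the exponent $C$ in the condition $n \ge q^C$.
The upper bound needs no such condition. At the extreme $n=\Theta(q^2)$, which includes projective and inversive planes,
it gives $\exp(n(\log n)^{O(1)})$ systems, so only a power of $\log n$ more in the exponent than the $n!$ relabellings of a single one.
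There, even existence is wide open.

\end{document}
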